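\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{example}{Example}
\newtheorem{problem}{Problem}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bde}{\mathbf{e}}
\newcommand{\bdv}{\mathbf{v}}
\newcommand{\bdx}{\mathbf{x}}
\newcommand{\bdz}{\mathbf{z}}
\newcommand{\bdo}{\mathbf{0}}
\newcommand{\la}{\lambda}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Qed}{\hfill$\Box$\medskip}

\title{The Inertia and the Tiny Eigenvalues of an Integer Matrix
at the Cost of Matrix Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A symmetric $n\times n$ matrix with $\beta$-bit integer entries can have an
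eigenvalue so small that a backward stable method needs on the order of
$n\beta$ bits to find its sign. The numerical kernel within $2^{-b}$, however,
lies close to a subspace whose dimension is inversely proportional to $b$. This
subspace is the general solution of a singular linear system, and it can be
computed at a cost independent of $b$. As a result, all eigenvalues are
obtained to $p$ significant bits in $\tO(n^\omega(\beta+p))$ bit operations,
whatever the condition number is. In particular, the exact inertia costs no
more than a matrix product, up to logarithmic factors. The algorithm is
deterministic for nonsingular matrices and Las Vegas for singular ones.
Positive semidefiniteness also has a certificate of essentially quadratic size
that needs neither interaction nor a cryptographic assumption.
\end{abstract}

\section{Introduction}

Deciding whether a symmetric matrix is positive definite, and more generally
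counting its positive, negative and zero eigenvalues, is a basic task in matrix
computation. For an $n\times n$ matrix with $\beta$-bit integer entries, the
natural benchmark is $\tO(n^\omega\beta)$ bit operations, the cost of
multiplying two such matrices. Linear system solving, the determinant, the rank
and the Smith form of a nonsingular matrix have all been brought down to this
cost \cite{BLS19,BLS20,Sto05,Sto09}. To our knowledge, it has remained open
whether the inertia can be. Exact elimination works with minors of about
$n\beta$ bits and costs $\tO(n^{\omega+1}\beta)$. The best bound we know comes
from applying Descartes' rule of signs to the characteristic polynomial,
computed by the Monte Carlo algorithm of Kaltofen and Villard \cite{KV}. Its
exponent of $n$ was $2.698$ when published. That exponent falls with the
exponent of matrix multiplication, but stays above it unless the latter is $2$.

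Numerical methods meet the same obstacle. Eigenvalue algorithms with small
backward error are now well understood \cite{BGKS,Col,Shah,Sob}, and symmetric
eigenvalues can be computed to a given absolute accuracy in nearly matrix
multiplication time. Finding the sign of the eigenvalue nearest zero in this
way takes a precision proportional to the logarithm of the condition number,
which again leads to $\tO(n^{\omega+1}\beta)$. Algorithms of high relative
accuracy \cite{DGE} avoid the extra precision, but they start from an accurate
rank-revealing decomposition, which is cheaply available only for special
classes of matrices.

This paper approaches the problem through an idea of Zeng \cite{Zeng}. A single
solution of a singular linear system is infinitely sensitive, while the whole
solution set has the finite condition number $\|A\|_2\|A^\dagger\|_2$, and
every backward accurate solution is close to that set. Zeng also shows that a
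nonsingular but very ill-conditioned system can usefully be treated as a
singular one: its solution is then located near a subspace that is computable
at modest precision \cite[\S\S 7--8]{Zeng}. We apply this idea to exact data at
about $\log_2 n$ tolerances, each the square of the one before. At every
tolerance, the eigenvectors of the smaller eigenvalues are backward accurate
solutions of a singular system whose condition is governed by that tolerance
alone. Since the determinant is a nonzero integer, the bound on the dimension
of the solution set halves whenever the precision doubles.

We shall prove that all eigenvalues of a symmetric integer matrix, and all
singular values of any integer matrix, can be computed to $p$ significant bits
in $\tO(n^\omega(\beta+p))$ bit operations. Randomness is needed only to find
the rank and a column basis of a singular matrix, and the output is always
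correct. Positive definiteness and the sign of a determinant are decided
deterministically. We also answer, for semidefiniteness, a question of
Kaltofen, Nehring and Saunders \cite{KNS} on certificates of essentially
quadratic size. Dumas and Kaltofen \cite{DK} answered it with an interactive
protocol, made non-interactive under cryptographic assumptions. Our certificate
is unconditional.

Several ingredients come from earlier work. The closest is that of Birmpilis,
Labahn and Storjohann \cite{BLS19}, who remove the power of two from a
determinant by a triangular transformation with few long columns. The matrix
$Z$ in \S\ref{s:ker} is a counterpart of theirs for the real absolute value,
which is the one that carries signs. Trading dimension for precision is also
familiar from Smith form computation \cite{EGV,Sto05}. Improving the condition
of a matrix by an exactly or very accurately applied transformation is the
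method of Clarkson \cite{Cla} and of Rump \cite{Rump}. Our Lemma~\ref{l:lift}
adapts high-order lifting \cite{PS,Sto05} to the numerical lifting used by Wan
\cite{Wan}, and determinant arguments for column selection are standard in
rank-revealing factorization \cite{GE}.

The main text gives the statements and outlines their proofs. The lemmas are in
Appendix~\ref{s:lem}, and the complete proofs are in Appendix~\ref{s:prf}.

\section{Preliminaries}\label{s:pre}

All matrices are real, $\|\cdot\|$ is the 2-norm, and $A^\dagger$ is the
Moore-Penrose inverse. We write $S\preceq T$ if $T-S$ is positive semidefinite.
For index sets $\cI$ and $\cJ$, the matrix $A_\cJ$ consists of the columns of
$A$ in $\cJ$, and $A_{\cI\cJ}$ is its submatrix with rows in $\cI$. In a
factorization $A=QR$, the columns of $Q$ are orthonormal and $R$ is square and
upper triangular with a positive diagonal. The {\em numerical kernel} of $A$
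within $\theta$ is spanned by the right singular vectors whose singular values
are at most $\theta$. Eigenvalues of a symmetric matrix are ordered as
$\la_1\le\cdots\le\la_n$. Its {\em inertia} is the triple of the numbers of
positive, negative and zero eigenvalues.

A matrix is computed {\em within} $\delta$ if a matrix of dyadic rationals is
produced that differs from it by at most $\delta$ in norm. Approximations of
symmetric matrices are taken to be symmetric. A number $\la$ is computed {\em
to $p$ significant bits} if a floating point number $\tilde\la$ is produced
with $|\tilde\la-\la|\le2^{-p}|\la|$. For $p\ge1$ this determines the sign of
$\la$, and it forces $\tilde\la=0$ when $\la=0$.

Cost always means bit operations, and $\tO$ hides powers of the logarithm of
its argument. Fix any $\omega$ larger than the exponent of matrix
multiplication. Two integer matrices of order $k$ with $b$-bit entries can then
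be multiplied at cost $\tO(k^\omega b)$.

Throughout the paper, the input $A$ is an integer matrix with at most $n$ rows
and at most $n$ columns, its entries are less than $2^\beta$ in magnitude, and
$\beta,p\ge1$ are integers. Set
\begin{equation}\label{mu}
L:=\beta+p+\lceil\log_2n\rceil+8,\qquad \mu:=2^L,
\qquad\mbox{so that}\quad \|A\|\le\frac{\mu}{512},\quad n\le\frac{\mu}{1024}.
\end{equation}
A matrix has {\em length} $h$ if its entries are integer multiples of
$\mu^{-h}$ and are at most $\mu^h$ in magnitude. Such an entry occupies $O(hL)$
bits. The {\em levels} are the powers of two $h=1,2,4,\ldots,h_*$, where $h_*$
is the first one that exceeds $n$.

Apart from textbook facts, we use four published results.
\begin{itemize}
\item[(R1)] (Sch\"onhage \cite{Sch}, with the error analysis of Sobczyk
\cite{Sob}.) For a symmetric $S$ of order $k$ and $0<\epsilon<1$, one can
compute a symmetric tridiagonal $T$ such that
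$\|S-QTQ^\top\|\le\epsilon\|S\|$ for some orthogonal $Q$. The algorithm is
deterministic and uses $\tO(k^\omega)$ floating point operations on
$O(\log(k/\epsilon))$ bits.
\item[(R2)] (Pan \cite{Pan}.) If a monic polynomial of degree $k$ has its zeros
in the unit disk and $b\ge\log_2k$, then all the zeros, with multiplicities,
can be computed within $2^{-b}$ deterministically at cost $\tO(k^2b)$.
\item[(R3)] (Storjohann \cite{Sto09}.) The rank of $A$ can be computed by a Las
Vegas algorithm at expected cost $\tO(n^\omega\beta)$.
\item[(R4)] (Kaltofen, Nehring and Saunders \cite{KNS}.) The rank of $A$ has a
certificate whose size and Monte Carlo verification cost are
$(n^2\beta)^{1+o(1)}$.
\end{itemize}

\section{Models of exact spectral decisions}

The following cases show why an absolute error bound on the eigenvalues may not
answer the question being asked, even when the entries are small.

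\begin{example}[Three matrices with different inertias]\label{e:three}\em
Define the $(n-1)\times n$ matrix $D$ by $(D\bdx)_i=x_{i+1}-10x_i$, a variant
of the bidiagonal matrix in \cite[\S 8]{Zeng}, and let
\[ A_t=D^\top D+t\,\bde_1\bde_1^\top,\qquad t=-1,\,0,\,1. \]
The vector $\bdz=(1,10,\ldots,10^{n-1})^\top$ spans the kernel of $D$, and
$\bdz^\top A_t\bdz=t$. Thus $A_1$ is positive definite, $A_0$ is singular and
$A_{-1}$ is indefinite. The identity
$x_1=10^{1-n}x_n-\sum_i10^{-i}(D\bdx)_i$ gives
\[ x_1^2\le2\cdot100^{1-n}\,x_n^2+\tfrac{2}{99}\,\|D\bdx\|^2, \]
so $|\la_1(A_t)|\le2\cdot100^{1-n}$ in all three cases. For $n=1000$, no entry
exceeds $101$ in magnitude, yet the smallest eigenvalues are all below
$10^{-1997}$ in magnitude. The other eigenvalues are at least $80$. The high
precision is needed in one direction only.
\end{example}

\begin{example}[Spectral thresholds]\em
The number of eigenvalues of $A$ below a rational number $u/v$, $v>0$, is part
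of the inertia of $vA-uI$. Similarly, a connected non-bipartite $d$-regular
graph with adjacency matrix $M$ is a Ramanujan graph exactly when
\[ 4(d-1)\,I-M^2+d^2\,\mathbf{1}\mathbf{1}^\top\succeq0. \]
Nothing in either question keeps the eigenvalues away from the threshold.
\end{example}

\begin{example}[Sums of squares]\label{e:sos}\em
A polynomial can be proved nonnegative by writing it as
$\mathbf{m}^\top A\,\mathbf{m}$, where $\mathbf{m}$ is a vector of monomials
and $A$ is a positive semidefinite rational matrix. Real zeros of the
polynomial force $A$ to be singular, and a rounded eigenvalue near zero proves
nothing. This application motivated the certificates in \cite{KNS}.
\end{example}

\section{Numerical kernels of an integer matrix}\label{s:ker}

If the columns of $A$ are independent, then $\det(A^\top A)\ge1$, and hence at
most $n/h$ singular values are below $\mu^{-h}$. A basis for the numerical
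kernel within $\mu^{-h}$, written with length $O(h)$, therefore occupies
$O(n^2L)$ bits for every $h$. The difficulty is to compute such a basis without
operating on the whole matrix at that length.

We remove a few equations from $A^\top A\,\bdx=\bdo$. For a set $\cI$ of
independent columns, the remaining system
\begin{equation}\label{sing}
 A_\cI^\top A\,\bdx=\bdo
\end{equation}
is singular if $\cI$ is a proper subset. Its smallest positive singular value
is at least $\|A_\cI^\dagger\|^{-2}$, however ill-conditioned $A$ is. The next
theorem chooses $\cI$ so that the general solution of (\ref{sing}) has both a
small dimension and a controlled sensitivity.

\begin{theorem}\label{t:ker}
Fix a constant $c\ge1$. There is a deterministic algorithm of cost
$\tO(n^\omega L)$ that decides whether the columns of $A$ are independent. If
they are, it reorders them and, at each level $h$, splits them into an initial
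segment $\cI_h$ and the remainder $\cJ_h$. Here $\cI_1=\emptyset$,
$\cJ_{h_*}=\emptyset$, and the following properties hold.
\begin{itemize}
\item[\em (i)] {\em Few columns account for the ill-condition:}
\[ |\cJ_h|\le n/h\qquad\mbox{and}\qquad\|A_{\cI_h}^\dagger\|\le\mu^{5h}. \]
\item[\em (ii)] {\em A vector with a small residual is near the general
solution:} The solution space $\cV_h$ of {\em (\ref{sing})} for $\cI=\cI_h$ has
dimension $|\cJ_h|$, and every vector $\bdv$ satisfies
\begin{equation}\label{near}
 \mathrm{dist}(\bdv,\cV_h)\le\mu^{10h}\,\|A^\top A\,\bdv\|.
\end{equation}
\item[\em (iii)] {\em The general solution is computed accurately:} A matrix
$P_h$ whose columns are an orthonormal basis of $\cV_h$ is computed within
$\mu^{-ch}$, with length $O(h)$. Moreover $P_1=I$.
\item[\em (iv)] {\em The range has a short and nearly orthogonal integer
basis:} Let $A=QR$ in the new column order. The algorithm computes a
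nonsingular upper triangular integer matrix $Z$ and the product $U=AZ$, and
\[ \|\mu^{-3}U-Q\|\le\mu^{-1}. \]
\end{itemize}
\end{theorem}

{\em Proof sketch.} Let $A_\cI=QR$, and let $Z$ be $\mu^3R^{-1}$ rounded to
integers. Some columns of $Z$ are long, but $U=A_\cI Z$ is an integer matrix of
length $O(1)$ with condition number near one. The identity
$A_\cI^\dagger=Z(U^\top U)^{-1}U^\top$ is exact, and lifting solves systems
with $U^\top U$ for $n/h$ right-hand sides to length $O(h)$ at cost
$\tO(n^\omega L)$. This yields a basis of $\cV_h$, on which the next level is
determined. Rounding errors do not pass from one level to the next. The details
are in Appendix~\ref{s:prf}. \Qed

The algorithm has the following form.
\begin{itemize}
\item[] start with $\cI=\emptyset$, with all columns in $\cJ$, and with $Z$ and
$U$ empty
\item[] {\tt for} $h=2,4,\ldots,h_*$ {\tt do}
\begin{itemize}
\item use $Z$ and $U$ to compute, to length $O(h)$, the basis $X$ of solutions
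of (\ref{sing}) whose rows in $\cJ$ form the identity matrix
\item form $S=(AX)^\top(AX)$ and $N=(S+\mu^{-4h}I)^{-1}$
\item run symmetric elimination on $N$, skipping every pivot below
$\mu^{4h}/(4n)$
\item move the skipped indices from $\cJ$ to $\cI$; if $|\cJ|>n/h$, report that
the columns are dependent and {\tt stop}
\item append the corresponding columns to $Z$ and $U$
\end{itemize}
\item[] {\tt end for}
\end{itemize}

\begin{remark}\em
The dimension of $\cV_h$ need not equal a numerical nullity of $A$, and no gap
between singular values is assumed. This freedom allows the pivots to be
examined in a fixed order, so the elimination can be done by block recursion.
\end{remark}

\section{Eigenvalues of a nonsingular symmetric matrix}\label{s:eig}

The inertia is the case $p=1$ of the following problem.

\begin{problem}[Eigenvalues to Relative Accuracy]\label{p:eig}
Given a symmetric integer matrix $A$ of order $n$, compute each of its
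eigenvalues to $p$ significant bits at cost $\tO(n^\omega(\beta+p))$, with no
assumption on the condition number.
\end{problem}

By (\ref{near}), a unit eigenvector with eigenvalue $\la$ is within
$\mu^{10h}\la^2$ of $\cV_h$. This is much less than $|\la|$ when $\la$ is
small, so the small eigenvalues can be recovered from the action of $A$ on
$\cV_h$. The Ritz values on $\cV_h$ are not suitable when $A$ is indefinite,
since the surplus directions in $\cV_h$ may produce spurious values near zero.
We use singular values of a shifted matrix instead.

\begin{theorem}\label{t:eig}
{\em Relative accuracy costs no more than absolute accuracy.} There is a
deterministic algorithm of cost $\tO(n^\omega(\beta+p))$ that decides whether a
symmetric integer matrix $A$ is singular and, if it is not, computes all its
eigenvalues to $p$ significant bits.
\end{theorem}

{\em Proof sketch.} Suppose the eigenvalues larger than $\theta$ in magnitude
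are known to relative accuracy, and the others are known within $\theta/\mu$.
Choose a shift $s=O(n\theta)$ such that $2s$ lies in a gap of the spectrum. For
each eigenvalue $\la_j$ near zero, $s-\la_j$ is then a singular value of $A-sI$
whose position in the sorted list is known. The singular value of $(A-sI)P_h$
in the same position agrees with it to better than $\theta^{3/2}$, at a level
$h$ proportional to $\log_\mu(1/\theta)$. It is found from a matrix of order at
most $n/h$ and length $O(h)$. Thus $\theta$ can be replaced by $\theta^{3/2}$,
and $O(\log n)$ rounds reach every eigenvalue. The details are in
Appendix~\ref{s:prf}. \Qed

\begin{corollary}\label{c:pd}
Positive definiteness of a symmetric integer matrix can be decided
deterministically at cost $\tO(n^\omega\beta)$. The same holds for computing
the inertia of a nonsingular one.
\end{corollary}

{\em Proof.} Take $p=1$ in Theorem~\ref{t:eig}. \Qed

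The Las Vegas algorithm of \cite{Sto05} computes a determinant exactly at the
cost of matrix multiplication. The sign and the leading bits need no
randomness.

\begin{corollary}\label{c:det}
The determinant of any square integer matrix can be computed to $p$ significant
bits deterministically at cost $\tO(n^\omega(\beta+p))$.
\end{corollary}

The proof is in Appendix~\ref{s:prf}.

\section{Singular matrices}\label{s:sing}

The bound $|\cJ_h|\le n/h$ fails when the exact kernel is large. Passing to a
maximal nonsingular principal submatrix preserves the signs of the nonzero
eigenvalues, but not their sizes. The basis $U$ in Theorem~\ref{t:ker}
preserves both, because it spans the range exactly and is nearly orthogonal.
This completes the solution of Problem~\ref{p:eig}.

\begin{theorem}\label{t:sing}
There is a Las Vegas algorithm of expected cost $\tO(n^\omega(\beta+p))$ that,
for any symmetric integer matrix $A$, computes all eigenvalues to $p$
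significant bits and the orthogonal projector onto the kernel within $2^{-p}$.
In particular, the exact inertia is computed, and positive semidefiniteness is
decided, at expected cost $\tO(n^\omega\beta)$.
\end{theorem}

{\em Proof sketch.} Find a column basis of $A$ using (R3), and apply
Theorem~\ref{t:ker} to it. The integer matrix $U^\top AU$ is nonsingular and
has length $O(1)$. Up to a small relative error, its eigenvalues are $\mu^6$
times the nonzero eigenvalues of $A$, and Theorem~\ref{t:eig} applies to it.
The details are in Appendix~\ref{s:prf}. \Qed

\begin{corollary}\label{c:svd}
All singular values of any integer matrix $A$, and the condition number
$\|A\|\,\|A^\dagger\|$, can be computed to $p$ significant bits by a Las Vegas
algorithm of expected cost $\tO(n^\omega(\beta+p))$. No randomness is used if
$A$ has full column rank.
\end{corollary}

{\em Proof.} Apply Theorem~\ref{t:eig} to $A^\top A$ with $p+3$ in place of
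$p$, and use Theorem~\ref{t:sing} if that matrix is singular. Then take square
roots. \Qed

\begin{remark}\em
The algorithm of Theorem~\ref{t:sing} is deterministic once a column basis is
given. We do not know how to find such a basis deterministically at the same
cost. The results extend to a Hermitian matrix $B+\mathrm{i}\,C$ with integer
$B$ and $C$ through the real symmetric matrix
$\left[\begin{smallmatrix}B&-C\\C&B\end{smallmatrix}\right]$, which has the
same eigenvalues with doubled multiplicities.
\end{remark}

\section{Certificates of semidefiniteness}\label{s:cert}

In Example~\ref{e:sos}, a reader would like to check the proof in little more
time than it takes to read the matrix. A {\em certificate} is a bit string
supplied along with $A$ to a randomized verifier. If the claimed property
holds, some certificate must be accepted with probability one. Otherwise every
certificate must be rejected with probability at least $1/2$. The certificates
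of semidefiniteness in \cite{KNS} occupy $(n^3\beta)^{1+o(1)}$ bits, of which
the verifier samples a part, and that paper leaves the following problem open.

\begin{problem}[Short Certificate of Semidefiniteness]\label{p:cert}
Find a certificate of positive semidefiniteness whose size and verification
cost are both $(n^2\beta)^{1+o(1)}$.
\end{problem}

\begin{theorem}\label{t:cert}
{\em Problem~\ref{p:cert} is solvable without any hardness assumption.}
Positive definiteness has a certificate of size and verification cost
$\tO(n^2\beta)$, which can be produced deterministically at cost
$\tO(n^\omega\beta)$. Positive semidefiniteness has a certificate of size and
verification cost $(n^2\beta)^{1+o(1)}$.
\end{theorem}

{\em Proof sketch.} As in the treatment of the determinant in \cite{KNS}, the
certificate lists the matrix products made by an algorithm, here that of
Theorem~\ref{t:ker}. The verifier checks them by the test of Freivalds
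\cite{Fre}. The certificate also contains an approximate Cholesky factor of
$P_h^\top AP_h$ for each level $h$. By (\ref{near}), each level squares the
bound on the magnitude of a possible negative eigenvalue, until the bound is
too small for an integer matrix. The details are in Appendix~\ref{s:prf}. \Qed

\appendix

\section{Lemmas}\label{s:lem}

In Lemmas~\ref{l:prod}--\ref{l:lift}, the exponent $\omega$ enters only through
the charge $\tO(k^\omega b)$ for an exact product of integer matrices of order
$k$ with $b$-bit entries. The estimates use only $\omega\ge2$. This observation
is needed for Theorem~\ref{t:cert}.

\begin{lemma}\label{l:prod}
Let $g\le h$ be levels. Let $X$ have $O(n/g)$ columns and length $O(g)$, let
$Y$ have $O(n/h)$ columns and length $O(h)$, and let both have at most $n$
rows. Then $XY$, when defined, can be computed exactly at cost
$\tO(n^\omega L)$. The same holds for $Y^\top Y$.
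\end{lemma}

{\em Proof.} Scale both matrices to integers. Writing $Y$ in base $\mu^g$ gives
$O(h/g)$ matrices of length $g$, with $O(n/g)$ columns in total. Multiplying
$X$ by all of them takes $O(g)$ square products of order $O(n/g)$ with
$O(gL)$-bit entries. The cost is
\[ \tO\big(g\,(n/g)^\omega\,gL\big)=\tO(n^\omega L). \]
The results occupy $O(n^2L)$ bits and are recombined by shifts and additions.
The matrix $Y^\top Y$ is a sum of $O(h)$ square products of order $O(n/h)$ with
$O(hL)$-bit entries, so the same count applies. \Qed

The next lemma is the usual block recursion run with guard bits
(cf.\ \cite{DDH}).

\begin{lemma}\label{l:chol}
There is an absolute constant $c_0$ with the following property. Let $S$ be
symmetric of order $k$ with $2^{-b}I\preceq S\preceq2^bI$, where
$b\ge1+\log_2k$. Let $F=F(S)$ be the upper triangular matrix with a positive
diagonal such that $F^\top SF=I$. If $t\ge1$ and $S$ is given within
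$2^{-t-c_0b}$, then $F$, $F^{-1}$ and $S^{-1}$ can be computed within $2^{-t}$
at cost $\tO(k^\omega(b+t))$.
\end{lemma}

{\em Proof.} Since $F^{-1}=F^\top S$ and $S^{-1}=FF^\top$, it suffices to treat
$F$. We have $\|F\|\le2^{b/2}$. For symmetric $E$,
\[ F^\top(S+E)F=I+\Delta\qquad\mbox{with}\qquad\|\Delta\|_F\le2^{2b}\|E\|. \]
If $\|\Delta\|_F\le1/2$, the Cholesky factor of $I+\Delta$ is
$I+O(\|\Delta\|_F)$ \cite[Theorem 10.8]{Hig}. Hence
$F(S+E)=F\cdot F(I+\Delta)$ satisfies
\begin{equation}\label{lip}
 \|F(S+E)-F(S)\|\le2^{O(b)}\,\|E\|
\end{equation}
once $\|E\|$ is below a small constant times $2^{-2b}$. We may therefore
replace $S$ by its approximation, increasing $b$ by one.

For $k=1$, compute an inverse square root. Otherwise split $S$ into halves and
use
\[
F=\begin{bmatrix}F_1&-F_1CF_2\\0&F_2\end{bmatrix},\qquad
F_1=F(S_{11}),\quad C=F_1^\top S_{12},\quad F_2=F(S_{22}-C^\top C).
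\]
The eigenvalues of $S_{11}$ and of the Schur complement $S_{22}-C^\top C$ lie
between the extreme eigenvalues of $S$, and all the matrices shown have norm
$2^{O(b)}$. By (\ref{lip}), it is enough to make the two recursive calls with
$t+O(b)$ in place of $t$. The depth is $\lceil\log_2k\rceil$, so all numbers
have $O(t+b\log(2k))$ bits. Each call makes $O(1)$ matrix products, and the
cost bound follows. \Qed

For a positive definite $N$, an index $j$ and a set $\cJ$ not containing $j$,
define the {\em pivot}
\begin{equation}\label{piv}
\pi(j,\cJ):=N_{jj}-N_{j\cJ}N_{\cJ\cJ}^{-1}N_{\cJ j}
=\min\big\{\bdx^\top N\bdx\;\big|\;x_j=1,\;\;x_i=0\mbox{ for }
i\notin\cJ\cup\{j\}\big\}.
\end{equation}

\begin{lemma}\label{l:sel}
Let $N$ be symmetric of order $k$ with $2^{-b}I\preceq N\preceq2^bI$, where
$b\ge1+\log_2k$, and let $N$ be given within $2^{-3b}$. Let $\tau>0$ be a
rational number of $O(b)$ bits. At cost $\tO(k^\omega b)$ one can find a set
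$\cJ$ for which the pivots $\pi_j:=\pi(j,\,\cJ\cap\{1,\ldots,j-1\})$ satisfy
\[ \pi_j\ge\tau/2\quad(j\in\cJ),\qquad\qquad\pi_j\le2\tau\quad(j\notin\cJ). \]
\end{lemma}

{\em Proof.} Put $\eta=1/(4k)$, and keep this value through the recursion. Call
$\tilde S$ a {\em good} approximation of $S$ if
$(1-\eta)S\preceq\tilde S\preceq(1+\eta)S$. The given approximation of $N$ is
good. By the minimum in (\ref{piv}), a good approximation changes every pivot
by a factor between $1-\eta$ and $1+\eta$.

For a matrix of order one, select its index if its entry is at least $\tau$.
For a larger matrix, apply the procedure to the leading half, obtaining a set
$\cJ'$. Take the Schur complement of the block $\cJ'\times\cJ'$, restricted to
the trailing half. Compute a good approximation of it by Lemma~\ref{l:chol},
and apply the procedure to that approximation, obtaining $\cJ''$. Return
$\cJ'\cup\cJ''$.

Minimizing first over the coordinates in $\cJ'$ in (\ref{piv}) shows that the
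pivots of the exact Schur complement are the required pivots of the current
matrix. Each index passes through at most $1+\lceil\log_2k\rceil\le k$ good
approximations. The number compared with $\tau$ at index $j$ is thus between
$(1-\eta)^k\pi_j\ge\pi_j/2$ and $(1+\eta)^k\pi_j\le2\pi_j$, which proves the
inequalities. For the same reason, all matrices in the recursion have
eigenvalues in $[2^{-b-1},2^{b+1}]$. A call of order $k'$ therefore costs
$\tO(k'^{\,\omega}b)$ apart from its two recursive calls. \Qed

\begin{lemma}\label{l:lift}
Let $G$ be a symmetric integer matrix of order at most $n$ with
$I\preceq G\preceq\mu^7I$. Let $C$ be an integer matrix of length $O(1)$ with
$k\ge1$ columns, and let $\ell\ge1$ satisfy $k\ell=O(n)$. Then every entry of
$G^{-1}C$ can be computed within $\mu^{-\ell}$ at a total cost of
$\tO(n^\omega L)$.
\end{lemma}

{\em Proof.} For integer matrices, write $M\equiv M'$ if $G^{-1}(M-M')$ is an
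integer matrix. Let $M$ have length $O(1)$ and $O(n)$ columns. By
Lemma~\ref{l:chol}, an integer matrix $K$ whose entries are within one of those
of $G^{-1}M$ can be found at cost $\tO(n^\omega L)$. Put
$\mathrm{red}(M):=M-GK$. Then $\mathrm{red}(M)\equiv M$, and the entries of
$G^{-1}\mathrm{red}(M)$ are at most one in magnitude. The entries of
$\mathrm{red}(M)$ are therefore at most $n\mu^7$, so lengths do not grow in the
iteration below.

Set $C_0=C$ and $W_0=\mathrm{red}(\mu I)$. For $i=0,1,\ldots$ with
$2^i\le\ell$, compute
\[
C_{2^i+j}=\mathrm{red}(W_iC_j)\quad(0\le j<2^i),\qquad\quad
W_{i+1}=\mathrm{red}(W_i^2).
\]
If $W\equiv aI$ for an integer $a$, then $WM\equiv aM$ for every integer matrix
$M$. By induction, $W_i\equiv\mu^{2^i}I$ and $C_j\equiv\mu^jC$. All the $C_j$
together have $O(n)$ columns, so each of the $O(\log n)$ steps costs
$\tO(n^\omega L)$.

The matrices $D_j=G^{-1}(\mu C_{j-1}-C_j)$, $1\le j\le\ell$, are integer
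matrices of length $O(1)$. They are found exactly, at the same cost, by
computing them within $1/4$ and rounding. Telescoping gives
\[ G^{-1}C=\sum_{j=1}^{\ell}\mu^{-j}D_j+\mu^{-\ell}\,G^{-1}C_\ell, \]
and the entries of $G^{-1}C_\ell$ are at most one in magnitude. Forming the sum
costs $\tO(n^2L)$. \Qed

\begin{lemma}\label{l:abs}
Let $S$ be symmetric of order $k$ with $\|S\|\le2^b$, where $b\ge1+\log_2k$. If
$S$ is given within $2^{-b-2}$, its ordered eigenvalues can be computed within
$2^{-b}$ deterministically at cost $\tO(k^\omega b)$.
\end{lemma}

{\em Proof.} By (R1) and Weyl's inequality, we obtain a symmetric tridiagonal
$T$ with $O(b)$-bit dyadic entries whose ordered eigenvalues are within
$2^{-b-1}$ of those of $S$. Scale $T$ by a power of two so that $\|T\|\le1$.
The three-term recurrence expresses its characteristic polynomial as an entry
of a product of $k$ polynomial matrices of order two. A balanced product tree
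computes this polynomial exactly at cost $\tO(k^2b)$. Now apply (R2) with
$O(b)$ bits. Taking real parts and sorting does not increase the largest error.
\Qed

\section{Proofs of theorems and corollaries}\label{s:prf}

{\em Proof of Theorem~\ref{t:ker}.} Columns are ordered as they enter $\cI$. We
show by induction that, unless the algorithm has stopped, at level $h$ it holds
\begin{itemize}
\item sets $\cI=\cI_h$ and $\cJ=\cJ_h$ that satisfy (i), where $A_\cI=QR$ has
independent columns,
\item an upper triangular integer matrix $Z$ whose entries are within one of
those of $\mu^3R^{-1}$, together with $U=A_\cI Z$.
\end{itemize}
At level one, $\cI$ is empty and there is nothing to prove. Operations on empty
matrices are omitted below.

\medskip
{\em Step 1: the matrices $Z$ and $U$.} The diagonal entries of $R^{-1}$ are at
least $1/\mu$, so $Z$ has a positive diagonal. Also
\begin{equation}\label{UQ}
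 \|U-\mu^3Q\|=\|A_\cI(Z-\mu^3R^{-1})\|\le n\|A\|\le\mu^2.
\end{equation}
Hence the integer matrix $G=U^\top U$ satisfies $I\preceq G\preceq\mu^7I$.
Since $Z$ is nonsingular,
\begin{equation}\label{pinv}
 A_\cI^\dagger=Z\,G^{-1}U^\top.
\end{equation}
The columns appended to $Z$ at a level $g\le h$ number at most
$|\cJ_{g/2}|\le2n/g$. Their entries are at most
$\mu^3\|A_{\cI_g}^\dagger\|+1$ in magnitude, so they have length $O(g)$.

\medskip
{\em Step 2: the general solution.} Let $X$ be the matrix whose rows in $\cI$
form $-A_\cI^\dagger A_\cJ$ and whose rows in $\cJ$ form the identity. Its
columns are a basis of $\cV_h$, and
\[ AX=(I-QQ^\top)A_\cJ,\qquad I\preceq X^\top X\preceq\mu^{10h+2}I. \]
For any $\bdv$, the vector $\bde=\bdv-X\bdv_\cJ$ vanishes on $\cJ$ and
satisfies $A_\cI^\top A_\cI\,\bde_\cI=A_\cI^\top A\bdv$. Thus
$\|\bde\|\le\|A_\cI^\dagger\|^2\|A^\top A\bdv\|$, which proves (ii).

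For any constant $c'$, the matrix $X$ can be computed within $\mu^{-c'h}$ at
cost $\tO(n^\omega L)$, as follows. The integer matrix $C=U^\top A_\cJ$ has
length $O(1)$ and at most $n/h$ columns. Approximate $G^{-1}C$ by
Lemma~\ref{l:lift}, and multiply the result by $Z$ according to (\ref{pinv}).
Since $\|Z\|=\mu^{O(h)}$, a value $\ell=O(h)$ suffices. The product with $Z$ is
a sum over its $O(\log n)$ blocks of columns, and Lemma~\ref{l:prod} applies to
each block by Step 1. Assertion (iii) follows for $P_h=X\,F(X^\top X)$ from
Lemmas~\ref{l:prod} and~\ref{l:chol}.

\medskip
{\em Step 3: the next splitting.} Now let $h\ge2$, and let $\cI$, $\cJ$, $X$,
$Q$ and $R$ belong to level $h/2$. Put
\[
\theta=\mu^{-2h},\qquad Y=AX,\qquad S=Y^\top Y,\qquad M=S+\theta^2I,
\qquad N=M^{-1}.
\]
The matrices $S$, $M$ and $N$ are indexed by $\cJ$ and have order at most
$2n/h$. The eigenvalues of $M$ lie in $[\mu^{-4h},\mu^2]$. By Step 2 and
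Lemmas~\ref{l:prod} and~\ref{l:chol}, we can compute $N$ accurately enough to
apply Lemma~\ref{l:sel} with $b=O(hL)$ and $\tau=1/(4n\theta^2)$. The cost is
$\tO(n^\omega L)$. Let $\cJ_h$ be the selected set, and put
$\cK=\cJ\setminus\cJ_h$ and $\cI_h=\cI\cup\cK$.

Suppose the columns of $A$ are independent. The matrix $S$ is the Schur
complement of $A_\cI^\top A_\cI$ in $A^\top A$, and $\det(A^\top A)$ is a
positive integer. Therefore
\[
\det M\ge\det S=\frac{\det(A^\top A)}{\det(A_\cI^\top A_\cI)}\ge\mu^{-2|\cI|}.
\]
The product of the selected pivots is $\det N_{\cJ_h\cJ_h}$, and each of them
is at least $\tau/2\ge\mu^{2h}$. By Jacobi's identity for the minors of an
inverse,
\[
\mu^{2h|\cJ_h|}\le\det N_{\cJ_h\cJ_h}=\frac{\det M_{\cK\cK}}{\det M}
\le\mu^{2|\cK|+2|\cI|}\le\mu^{2n}.
\]
Thus $|\cJ_h|\le n/h$. If this inequality fails, the algorithm stops and
correctly reports that the columns are dependent.

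The rest of the step does not assume independence. The Schur complement of
$N_{\cJ_h\cJ_h}$ in $N$ is $(M_{\cK\cK})^{-1}$. Its diagonal entries are
$\pi(j,\cJ_h)\le\pi_j\le2\tau$, by (\ref{piv}) and Lemma~\ref{l:sel}. Its norm
is at most its trace, which is at most $2n\tau=1/(2\theta^2)$. Hence
$M_{\cK\cK}\succeq2\theta^2I$, and
\begin{equation}\label{SKK}
 S_{\cK\cK}\succeq\theta^2I.
\end{equation}
For $\bdx=(\bdx_\cI,\bdx_\cK)$, the two terms in
\[ A_{\cI_h}\bdx=A_\cI\,(\bdx_\cI+A_\cI^\dagger A_\cK\bdx_\cK)+Y_\cK\bdx_\cK \]
are orthogonal. With $a=\mu^{5h/2}\ge\|A_\cI^\dagger\|$, it follows that
\[
\|\bdx_\cK\|\le\theta^{-1}\|A_{\cI_h}\bdx\|,\qquad
\|\bdx_\cI\|\le a\,\|A_{\cI_h}\bdx\|+a\,\|A\|\,\|\bdx_\cK\|.
\]
So the columns of $A_{\cI_h}$ are independent. Since $h\ge2$,
\[
\|A_{\cI_h}^\dagger\|\le\theta^{-1}a\,(2+\|A\|)\le\mu^{9h/2+1}\le\mu^{5h}.
\]
This proves (i) at level $h$.

\medskip
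{\em Step 4: the new columns of $Z$.} Let $F=F(S_{\cK\cK})$. The columns of
$Y_\cK F$ are orthonormal and orthogonal to those of $Q$. The inverse of the
triangular factor of $A_{\cI_h}$ is therefore
\[ \begin{bmatrix}R^{-1}&-A_\cI^\dagger A_\cK F\\0&F\end{bmatrix}. \]
The old columns are unchanged. The new ones are given by $X_\cK F$ with its
zero rows in $\cJ_h$ removed. By (\ref{SKK}), Step 2 and Lemmas~\ref{l:prod}
and~\ref{l:chol}, the matrix $\mu^3X_\cK F$ can be computed within $1/4$.
Rounding to the nearest integers preserves the zero entries and gives the new
columns of $Z$. The new columns of $U$ follow from Lemma~\ref{l:prod} with
$g=1$. This completes the induction.

There are $O(\log n)$ levels, each of cost $\tO(n^\omega L)$. If level $h_*$ is
completed, then $|\cJ_{h_*}|<1$. All columns are then independent, and
(\ref{UQ}) is assertion (iv). \Qed

{\em Proof of Theorem~\ref{t:eig}.} Run the algorithm of Theorem~\ref{t:ker}
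with a sufficiently large constant $c$. It decides singularity, so assume that
$A$ is nonsingular. Since $|\det A|\ge1$,
\begin{equation}\label{low}
 |\la_j|>\mu^{-n}\qquad\mbox{for all }j.
\end{equation}
We maintain an integer $w\ge40$ and numbers $\tilde\la_1,\ldots,\tilde\la_n$
such that
\begin{equation}\label{inv}
 |\tilde\la_j-\la_j|\le\mu^{-1}\max\{|\la_j|,\theta\},\qquad\theta=\mu^{-w}.
\end{equation}
Lemma~\ref{l:abs} establishes this for $w=40$. Once $w\ge n$, the relative
errors are at most $1/\mu$ by (\ref{low}), and rounding to $L$ significant bits
finishes the computation. For $w<n$, we show how to pass from $w$ to
$w'=\lceil3w/2\rceil$ at cost $\tO(n^\omega L)$. Only $O(\log n)$ such rounds
are needed.

If $|\tilde\la_j|>2\theta$, then $|\la_j|>\theta$, and $\tilde\la_j$ already
satisfies (\ref{inv}) for $w'$. Call the other indices {\em active}. An active
index has $|\la_j|\le3\theta$.

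\medskip
{\em Step 1: the shift.} The $n+1$ open intervals of radius $5\theta$ centered
at $10\theta,20\theta,\ldots,10(n+1)\theta$ are disjoint. Choose one that
contains no $\tilde\la_l$, and call its center $2s$. Let $q$ be the number of
indices $l$ with $\tilde\la_l<2s$. Both functions
$\la\mapsto\la\pm\mu^{-1}\max\{|\la|,\theta\}$ are increasing, and they differ
from $\la$ by less than $\theta$ at $\la=2s\pm4\theta$. By (\ref{inv}),
$\tilde\la_l\le2s-5\theta$ implies $\la_l<2s-4\theta$, and
$\tilde\la_l\ge2s+5\theta$ implies $\la_l>2s+4\theta$. Hence
\[
\la_l<2s-4\theta\quad(l\le q),\qquad\qquad\la_l>2s+4\theta\quad(l>q).
\]

Let $j$ be active. Since $s\ge5\theta$, we have $j\le q$, and the number
$d=s-\la_j$ is positive and lies in $[s-3\theta,s+3\theta]$. For $j\le l\le q$
we have $-d\le\la_l-s<d$. For $l<j$ and for $l>q$ we have $|\la_l-s|\ge d$.
Write $\nu_i(\cdot)$ for the $i$-th smallest singular value and put $B=A-sI$.
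Then
\begin{equation}\label{pos}
 s-\la_j=\nu_i(B),\qquad i=q-j+1.
\end{equation}

\medskip
{\em Step 2: restriction to the general solution.} Let $h$ be the largest power
of two with $40h\le w$. It is a level, and $w<80h$. Let $\mathcal{W}$ be the
$i$-dimensional span of orthonormal eigenvectors for $\la_j,\ldots,\la_q$.
These eigenvalues are at most $2s\le\mu\theta$ in magnitude. By (\ref{near}),
every unit vector $\bdv\in\mathcal{W}$ satisfies
\[
\|\bdv-\Pi\bdv\|\le\eta:=\mu^{10h+2-2w}\le\tfrac12,\qquad
\mbox{where }\Pi=P_hP_h^\top.
\]
Thus $\Pi\mathcal{W}$ is an $i$-dimensional subspace of $\cV_h$, with
$\|B\Pi\bdv\|\le d+\eta\|B\|$ and $\|\Pi\bdv\|\ge1-\eta$. The min-max principle
and $d\le\|B\|\le\mu/4$ give
\begin{equation}\label{sand}
d=\nu_i(B)\le\nu_i(BP_h)\le\frac{d+\eta\|B\|}{1-\eta}
\le d+4\eta\|B\|\le d+\mu\eta.
\end{equation}
Since $10h\le w/4$ and $w\ge40$, we have $10h+3-2w\le-w'-2$. Therefore
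$\mu\eta\le\mu^{-w'-2}$.

\medskip
{\em Step 3: the update.} The matrix $(BP_h)^\top(BP_h)$ has order at most
$n/h$, and $w'=O(h)$. By Theorem~\ref{t:ker}(iii) and Lemmas~\ref{l:prod}
and~\ref{l:abs}, its eigenvalues can be computed within $\mu^{-2w'-5}$ at cost
$\tO(n^\omega L)$. Here $BP_h$ is formed as $AP_h-sP_h$. Replacing negative
values by zero and taking square roots gives numbers $\tilde\nu_i$ within
$\mu^{-w'-2}$ of $\nu_i(BP_h)$. This one computation serves all active indices.
For each active $j$, set
\[ \tilde\la_j:=s-\tilde\nu_{q-j+1}. \]
By (\ref{pos}) and (\ref{sand}), the error is at most
$2\mu^{-w'-2}\le\mu^{-1}\mu^{-w'}$. So (\ref{inv}) holds for $w'$. The $n$
numbers $\tilde\la_j$ have $O(nL)$ bits each, and the remaining work in the
round costs $\tO(n^2L)$. \Qed

{\em Proof of Corollary~\ref{c:det}.} Theorem~\ref{t:ker} decides whether
$\det A=0$. If it is not zero, apply Theorem~\ref{t:eig} to $A^\top A$ with
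$p+\lceil\log_2n\rceil+3$ significant bits. The square root of the product of
the eigenvalues gives $|\det A|$ to $p$ significant bits.

The sign of $\det A$ is the sign of the column reordering times $\det Q$, where
the orthogonal matrix $Q$ is known within $1/\mu$ by Theorem~\ref{t:ker}(iv).
Compute the eigenvalues of $Q+Q^\top$ within $3/\mu$ by applying
Lemma~\ref{l:abs} to $\mu^{-3}(U+U^\top)$. Some point $\gamma\in[-1,1]$ is at
distance at least $1/(n+1)>3/\mu$ from all the computed values. We therefore
know the exact number $m$ of eigenvalues of $Q+Q^\top$ below $\gamma$. Each
conjugate pair of non-real eigenvalues of $Q$ contributes zero or two to $m$.
So $m$ has the parity of the multiplicity of the eigenvalue $-1$ of $Q$, and
$\det Q=(-1)^m$. \Qed

{\em Proof of Theorem~\ref{t:sing}.} Compute the rank $r$ by (R3). The case
$r=0$ is trivial. A nonzero minor of order $r$ is at most $\mu^n$ in magnitude,
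so it has at most $nL$ prime divisors. Choose a random prime among the first
$2nL$ primes, and find a column basis of $A$ modulo that prime by fast
elimination \cite{IMH}. Repeat until $r$ columns are found. At most two trials
are expected, each of cost $\tO(n^\omega L)$. The columns found are a basis of
the range of $A$.

Apply Theorem~\ref{t:ker} to these columns. The columns of $U$ and those of $Q$
span exactly the range of $A$. Hence $U=\mu^3Q(I+E)$ with $\|E\|\le1/\mu$. The
projector onto the kernel of $A$ is $I-QQ^\top$, and it is within
$3/\mu\le2^{-p}$ of $I-\mu^{-6}UU^\top$.

The eigenvalues of $Q^\top AQ$ are the $r$ nonzero eigenvalues of $A$. The
integer matrix
\[ \hat A=U^\top AU=\mu^6\,(I+E)^\top(Q^\top AQ)(I+E) \]
is thus nonsingular, and its entries have $O(L)$ bits. By Ostrowski's theorem
\cite[Theorem 4.5.9]{HJ},
\[
\la_j(\hat A)=\mu^6\,\rho_j\,\la_j(Q^\top AQ)\qquad\mbox{with}\qquad
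(1-\mu^{-1})^2\le\rho_j\le(1+\mu^{-1})^2.
\]
Compute the eigenvalues of $\hat A$ to $p+2$ significant bits by
Theorem~\ref{t:eig}, divide them by $\mu^6$, and add $n-r$ zeros. \Qed

{\em Proof of Theorem~\ref{t:cert}.} Take $p=1$, and consider positive
definiteness first. Put $T_h=P_h^\top AP_h$. The algorithm of
Theorem~\ref{t:ker}, followed by products of the kinds in Lemma~\ref{l:prod},
decides nonsingularity and computes approximations $\tilde T_h$ within
$\mu^{-17h}$ of $T_h$ at all levels. (The count for $Y^\top Y$ in that lemma
also applies to two different factors of the same shape.) This computation uses
only Lemmas~\ref{l:prod}--\ref{l:lift}.

\medskip
{\em The verifier.} For each level, the certificate contains a square matrix
$C_h$ of order $|\cJ_h|$ and length $O(h)$. The verifier runs the computation
above and forms $C_h^\top C_h$. It accepts if $A$ is nonsingular and, at every
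level, all entries of $\tilde T_h-C_h^\top C_h$ are at most $3\mu^{-17h}$ in
magnitude.

The verifier does not multiply matrices. Whenever it needs a product of integer
matrices of order $k$ with $b$-bit entries, it reads the result from the
certificate and tests it on a random vector of zeros and ones. The test costs
$\tO(k^2b)$ and rejects a wrong product with probability at least $1/2$. By the
observation at the start of Appendix~\ref{s:lem}, the cost estimates now hold
with $\omega=2$. With correct products, the verification cost, and hence the
size of the certificate, is $\tO(n^2\beta)$. The verifier rejects if it exceeds
this bound.

\medskip
{\em Completeness.} If $A$ is positive definite, then $T_h\succeq0$. Use
Lemma~\ref{l:chol} to approximate the Cholesky factor of $T_h+\mu^{-17h}I$.
This gives $C_h$ with $\|T_h-C_h^\top C_h\|\le2\mu^{-17h}$, and the verifier
accepts. Producing all the $C_h$ and all the products costs
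$\tO(n^\omega\beta)$.

\medskip
{\em Soundness.} If a listed product is wrong, the first such product is
rejected with probability at least $1/2$. Suppose that all products are correct
and that the verifier accepts. Then $A$ is nonsingular, and at every level
\begin{equation}\label{Th}
 T_h\succeq-(3n+1)\,\mu^{-17h}I\succeq-\tfrac12\,\mu^{-16h}I.
\end{equation}
Assume $A$ has an eigenvalue $\la<0$ with a unit eigenvector $\bdv$. We claim
that $|\la|\le\mu^{-16h}$ at every level. For $h=1$, this follows from $T_1=A$.

Let $h\ge2$, so that $|\la|\le\mu^{-8h}$ by induction. Let $\Pi=P_hP_h^\top$
and $\bde=\bdv-\Pi\bdv$. Then $\bdv^\top\bde=\|\bde\|^2$, and
$\|\bde\|\le\mu^{10h}\la^2$ by (\ref{near}). From (\ref{Th}),
\[
-\tfrac12\,\mu^{-16h}\le(\Pi\bdv)^\top A\,(\Pi\bdv)
=\la-2\la\|\bde\|^2+\bde^\top A\bde
\le\la+\mu^{20h+1}\la^4\le\tfrac12\,\la,
\]
where the last step uses $\mu^{20h+1}|\la|^3\le\mu^{1-4h}\le1/2$. This proves
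the claim. At $h=h_*>n$, it contradicts (\ref{low}). So $A$ is positive
definite.

\medskip
{\em Semidefiniteness.} If a symmetric matrix of rank $r$ has a nonsingular
principal submatrix of order $r$, the Schur complement of that submatrix is
zero. Hence a symmetric matrix of rank $r$ is positive semidefinite exactly
when it has a positive definite principal submatrix of order $r$. The
certificate consists of the rank certificate (R4), the $r$ indices of such a
submatrix, and the certificate above for that submatrix. \Qed

\end{document}
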